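\documentclass[oneside]{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title[The Green--Griffiths--Lang Problem for Foliations]{On the Green--Griffiths--Lang Problem\\ for Foliations of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a foliation of general type and rank $r$ on a complex projective manifold. We prove that one proper algebraic subset contains every leaf parametrized by $\C^r$ and every algebraic leaf which is not of general type. Outside this subset the degree of an algebraic leaf is bounded linearly by its canonical volume. There is no restriction on the dimension, the rank or the singularities of $\F$, and no reduction of singularities is used.
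\end{abstract}

\maketitle

\section{Introduction}

In \cite{GG}, Green and Griffiths asked whether every entire curve in a projective manifold of general type is algebraically degenerate. Lang \cite{La} predicted that a single proper subvariety contains all these curves, together with all subvarieties which are not of general type. For a foliation $\F$ of rank $r$ with canonical singularities and big canonical bundle $K_\F$, the corresponding question about leaves is: ``Is there a proper subvariety containing every leaf parametrized by $\C^r$?'' This is the equidimensional case of the generalized Green--Griffiths--Lang conjecture of Gasbarri, Pacienza and Rousseau \cite{GPR}.

When $r$ is the dimension of the manifold the answer is classical, see \cite{KO}. On surfaces it comes from McQuillan's refined tautological inequality \cite{Mc1}, see also \cite{Br}. In the preprint \cite{Mc2} McQuillan extended that inequality to foliations of rank one with canonical singularities in higher dimension. Foliations of codimension one on threefolds are treated in \cite{GPR}. The difficulty is that a section of $K_\F^{\otimes m}$, restricted to a leaf, may acquire poles at the singular points of $\F$. These works control the poles through the local structure of mild singularities. To our knowledge, a general reduction to such singularities is available only up to dimension three \cite{Se,Ca,MP}.

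Demailly \cite{De} avoids the poles by changing the hypothesis. He replaces $K_\F$ by the image $I\otimes K_\F$ of the sheaf of holomorphic $r$-forms, where $I$ is the ideal of the singular scheme. If this sheaf is big then the Ahlfors--Schwarz lemma applies, as was shown by Deng \cite{Dg}. But on a given manifold the condition fails even for the generic foliation of the plane, see Example \ref{generic}.

We start instead from the method by which Pereira \cite{Pe} bounded the degree of invariant curves on $\PP^2$. He works with the birationally invariant plurigenera of $\F$. He traps a curve in a divisor of known degree by showing that there are more global sections than conditions imposed by the curve. We make the same count, with the curve replaced by the set of all valuations at which a pluricanonical form has a pole along the leaves.

We say that $\F$ is of \emph{general type} if the pluricanonical forms which stay holomorphic on every birational model define a generically finite map. For canonical singularities this just means that $K_\F$ is big. Our first result is:

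\begin{theorem}\label{entire}
Let $\F$ be a foliation of general type and rank $r$ on a complex projective manifold $X$. There is a proper algebraic subset $Z\subset X$ containing the image of every meromorphic map $\C\times\D^{r-1}\dashrightarrow X$ which is tangent to $\F$ and has generic rank $r$.
\end{theorem}

Here $\D$ is the unit disc. In particular the question above has a positive answer. For $r=1$, the set $Z$ contains all entire curves tangent to $\F$.

The same set governs the algebraic leaves. We write $\vol(V)$ for the volume of the canonical bundle of a desingularization of $V$.

\begin{theorem}\label{algebraic}
Let $\F$ and $X$ be as in Theorem \ref{entire}, and let $A$ be a very ample divisor on $X$. There are a proper algebraic subset $Z\subset X$ and an integer $q$ such that every algebraic leaf $V\not\subset Z$ is of general type and satisfies
\[
 A^r\cdot V\le q^r\vol(V).
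\]
For $r=1$ this reads $A\cdot V\le q(2g-2)$, where $g$ is the geometric genus of $V$.
\end{theorem}

For degree bounds on surfaces see \cite{Pe,PS,Va,XZ}. For bounds in higher dimension which involve the singularities of the leaf see \cite{EK}.

Both theorems follow from the next one, which shows that the two notions of general type agree up to blowing up. It serves as our substitute for a reduction of singularities. The idea of making the contribution of the singular points small by many blow-ups is McQuillan's, for reduced singularities on surfaces \cite{Mc1}.

\begin{theorem}\label{model}
A foliation on a complex projective manifold $X$ is of general type if and only if Demailly's sheaf $I\otimes K_\F$ is big on some smooth projective birational model of $X$.
\end{theorem}

We also show that on $\PP^n$ the constants depend only on $n$ and on the degree and the height of $\F$. We end with examples showing that neither the hypothesis nor the change of model can be dropped.

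\section{The plurigenera of foliations with arbitrary singularities}

In this section and the next, $X$ is a smooth projective variety of dimension $n$ over an algebraically closed field $k$ of characteristic zero. We write $K=k(X)$ and fix a very ample divisor $A$. A \emph{model} is a smooth projective variety with a birational morphism to $X$. Pull-backs of divisors to higher models are omitted from the notation.

A \emph{valuation} is a real valuation $v$ of $K$ which is trivial on $k$, and $\OO_v$ is its ring. It is \emph{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on some model. Every valuation has a center on every model. For a $\Q$-divisor $D$ or an ideal sheaf $I$ on a model, $v(D)$ and $v(I)$ are computed from local equations at the center.

A \emph{foliation} of rank $r\ge1$ is an $r$-dimensional $K$-subspace $\F\subset\mathrm{Der}_k(K)$ closed under the Lie bracket. On a model $Y$ it determines a saturated subsheaf of $TY$, whose dual determinant is the \emph{canonical bundle} $K_{\F,Y}$. Restriction of forms gives a map $\Omega^r_Y\to K_{\F,Y}$ with image $I_Y\otimes K_{\F,Y}$. The ideal $I_Y$ defines the singular scheme, which has codimension at least two.

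Let $\nu:Y'\to Y$ be a model on which $I_Y$ becomes invertible, say equal to $\OO(-E)$. The line bundle
\begin{equation}\label{L}
 L=\nu^*K_{\F,Y}\otimes\OO(-E)
\end{equation}
is a quotient of $\nu^*\Omega^r_Y$. We say that $I_Y\otimes K_{\F,Y}$ is \emph{big} if $L$ is big.

\begin{definition}
A \emph{form of weight $m\ge 1$} is a nonzero element $s$ of the line $(\bigwedge^r\F^*)^{\otimes m}$. It is \emph{b-regular} if it is a regular section of $K_{\F,Y}^{\otimes m}$ for every model $Y$. The foliation is of \emph{general type} if there are b-regular forms $s_0,\dots,s_n$ of the same weight such that the ratios $s_1/s_0,\dots,s_n/s_0$ are algebraically independent. The least such weight is the \emph{height} of $\F$.
\end{definition}

Recall that $\F$ has canonical singularities on $X$ if $K_{\F,Y}-K_{\F,X}$ is effective for every model $Y$. In that case every nonzero section of $K_{\F,X}^{\otimes m}$ is b-regular, so $\F$ is of general type exactly when $K_{\F,X}$ is big. On surfaces we recover the notions used in \cite{Pe}.

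Fix a form $s$ of weight $m$. For $x=(x_1,\dots,x_r)\in K^r$, let $dx$ be the restriction of $dx_1\wedge\dots\wedge dx_r$ to $\F$, and put
\[
 h_x=(dx)^{\otimes m}/s\in K .
\]
If $v$ has center $y$ on $Y$, we define the \emph{pole order} of $s$ at $v$ by
\begin{equation}\label{pole}
 p_Y(v)=\min\{v(h_x): x\in\OO_{Y,y}^{\,r}\}=m\,v(I_Y)-v(\dv_Y s).
\end{equation}
The two expressions agree because these forms $dx$ generate $I_Y\otimes K_{\F,Y}$ at $y$. The first expression shows that $p_{Y_1}\le p_Y$ when $Y_1$ dominates $Y$. Since $I_Y$ is trivial at the generic point of every divisor of $Y$, we also obtain the criterion
\begin{equation}\label{criterion}
 s \text{ is b-regular}\iff\text{each divisorial $v$ admits $x\in\OO_v^{\,r}$ with $v(h_x)\le0$.}
\end{equation}

\section{Bounds for the poles of a pluricanonical form}

In general there is no model on which $p_Y\le0$, see Example \ref{saddle}. We prove that the poles can nevertheless be absorbed by a divisor of arbitrarily small degree.

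\begin{proposition}\label{main}
Let $s$ be a b-regular form and let $\varepsilon>0$ be rational. There are a model $Y$ and an effective $\Q$-divisor $\Sigma\sim_\Q\varepsilon A$ on $X$ such that $p_Y(v)\le v(\Sigma)$ for every valuation $v$.
\end{proposition}

We begin with the count of sections. The statement is an algebraic form of the principle that negligible sets are pluripolar \cite{BT,BJ}. The monotonicity argument in its proof is familiar from that theory and from \cite{DF}.

\begin{lemma}\label{count}
Let $(u_\alpha)$ be a countable family in $K$ and let $b_\alpha$ be positive integers. Assume that, for a fixed effective divisor $\Delta$ on $X$, the polar divisor of $u_\alpha$ is at most $b_\alpha\Delta$. Put
\[
 \Phi(v)=\inf_\alpha v(u_\alpha)/b_\alpha .
\]
Suppose that $\Phi(v)\le0$ for every divisorial $v$. Then for every rational $\varepsilon>0$ there is an effective $\Q$-divisor $\Sigma\sim_\Q\varepsilon A$ with $\Phi(v)\le v(\Sigma)$ for every valuation $v$.
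\end{lemma}

\begin{proof}
Discard the zero functions and number the others $u_1,u_2,\dots$, with repetitions if necessary. Enlarge $\Delta$ so that $\Delta\sim aA$ with $a\ge1$, and fix an integer $T\ge a/\varepsilon$.

For each $l$ put $b=b_1\cdots b_l$. Consider the linear system spanned by the functions $u_\alpha^{b/b_\alpha}$ with $\alpha\le l$, and the one spanned by these functions and $1$. Resolving both, we get a tower of models $Y_l$ and $\Q$-divisors $B_l,C_l$ on $Y_l$ such that $bB_l$ and $bC_l$ are globally generated Cartier divisors and
\[
 v(B_l)=-\min_{\alpha\le l}v(u_\alpha)/b_\alpha,\qquad v(C_l)=\max\{v(B_l),0\}
\]
for every valuation $v$. Both sequences increase with $l$ and are bounded above by $\Delta$. The effective divisors $E_l=C_l-B_l$ decrease with $l$ and satisfy $v(E_l)\ge\Phi(v)$. By hypothesis, $v(E_l)\to0$ for each divisorial $v$.

Put $N_l=\Delta+TB_l$, which is nef. We claim that
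\begin{equation}\label{small}
 E_l\cdot N_l^{n-1}\longrightarrow0 .
\end{equation}
A product of nef divisors does not decrease when one factor is replaced by a larger nef divisor. Hence $B_l\cdot N_l^{n-1}$ and $C_l\cdot N_l^{n-1}$ increase to finite limits $\beta\le\gamma$. For $l'\ge l$ we have
\[
 C_l\cdot N_l^{n-1}\le C_{l'}\cdot N_l^{n-1}
 =B_{l'}\cdot N_l^{n-1}+E_{l'}\cdot N_l^{n-1}\le\beta+E_{l'}\cdot N_l^{n-1}.
\]
The last term depends only on the push-forward of $E_{l'}$ to $Y_l$. This push-forward is supported on $E_l$, and its coefficients tend to zero as $l'\to\infty$. Therefore $\gamma\le\beta$, which proves \eqref{small}.

Fix $l$ such that $nT\,E_l\cdot N_l^{n-1}<\Delta^n$, and put $E=bE_l$. For a positive integer $t$, the sections of $tb\Delta$ on $Y_l$ which vanish on $tTE$ form a subspace of codimension at most
\[
 \sum_{j=0}^{tT-1}h^0\bigl(E,\OO_E(tb\Delta-jE)\bigr).
\]
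The divisor $tbN_l-(tb\Delta-jE)=j\,bC_l+(tT-j)\,bB_l$ is globally generated. A general section of it is not a zero divisor on $E$, because $E$ has no embedded components. So every term of the sum is at most $h^0(E,\OO_E(tbN_l))$. By asymptotic Riemann--Roch for nef divisors \cite[\S1.4]{Laz}, the codimension is at most
\[
 \frac{(tb)^n}{(n-1)!}\,T\,E_l\cdot N_l^{n-1}+O(t^{n-1}).
\]
On the other hand,
\[
 h^0(X,tb\Delta)=\frac{(tb)^n}{n!}\,\Delta^n+O(t^{n-1}).
\]
For large $t$ there is therefore a nonzero section $\sigma$ of $tb\Delta$ with $\dv\sigma\ge tbT\,E_l$ on $Y_l$. The divisor $\Sigma=\dv(\sigma)/(tbT)$ satisfies $v(\Sigma)\ge\Phi(v)$ for all $v$, and $\Sigma\sim_\Q(a/T)A$. Adding an effective $\Q$-divisor, we may replace $a/T$ by $\varepsilon$.
\end{proof}

The next lemma is a variant of Zariski's argument for reaching a divisorial valuation by blow-ups.

\begin{lemma}\label{divisorial}
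Let $K'$ be a field containing $K$, and let $w$ be a discrete valuation of $K'$ which is trivial on $k$. Suppose that $\delta_1,\dots,\delta_n$ are $k$-derivations of $K'$ which preserve the ring of $w$, and whose restrictions to $K$ are linearly independent over $K'$. Then the restriction of $w$ to $K$ is trivial or divisorial.
\end{lemma}

\begin{proof}
Normalize $w$ to take integer values. On a model $Y$ choose \'etale coordinates $y_1,\dots,y_n$ at the center of $w$, and put $J(Y)=w(\det(\delta_iy_j))$. This is a nonnegative integer which does not depend on the coordinates.

Suppose that the center has codimension at least two. Let $Y_1\to Y$ be a model which, near the generic point of the center, is the blow-up of the center. Its Jacobian vanishes at the new center, so $J(Y_1)<J(Y)$ by the chain rule. After finitely many such steps the center has codimension at most one, and the lemma follows.
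\end{proof}

Let $x\in K^r$ with $dx\neq0$, and let $\partial_1,\dots,\partial_r$ be the basis of $\F$ defined by $\partial_ix_j=\delta_{ij}$. These derivations commute, since their brackets lie in $\F$ and kill $x_1,\dots,x_r$. Given generators $f=(f_1,\dots,f_N)$ of the field $K$ over $k$, define
\begin{equation}\label{Phi}
 \Phi_{x,f}(v)=\inf_{j,\ |\alpha|\ge1}\ \frac{v\bigl((\partial^\alpha f_j)^{mr}\,h_x^{|\alpha|}\bigr)}{|\alpha|},
\end{equation}
where $\alpha$ runs over $\N^r$. This function compares the size of $s$ with the radius of convergence of the Taylor series of the leaf. The following statement is a non-archimedean Schwarz lemma.

\begin{lemma}\label{schwarz}
If $s$ is b-regular, then $\Phi_{x,f}(v)\le0$ for every divisorial $v$.
\end{lemma}

\begin{proof}
Put $g=1/h_x$, so that $s=g\,(dx)^{\otimes m}$. Normalize $v$ to have value group $\mathbb Z$, with uniformizer $\varpi$. If the lemma fails, there are rational numbers $\rho<\rho'$ such that
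\[
 v(g)<mr\rho\qquad\text{and}\qquad v(\partial^\alpha f_j)\ge|\alpha|\rho'\quad\text{for all $j$ and all $|\alpha|\ge1$}.
\]
Let $\Lambda$ be obtained from the completion of $K$ by adjoining a root of $\varpi$, chosen so that $\Lambda$ contains an element $\pi$ with $v(\pi)=-\rho$. Taylor's formula gives an embedding of $k$-algebras
\[
 \tau:K\longrightarrow\Lambda[[z_1,\dots,z_r]],\qquad
 \tau(a)=\sum_\alpha\frac{\partial^\alpha a}{\alpha!}\,\pi^{|\alpha|}z^\alpha ,
\]
and $\partial\tau(a)/\partial z_i=\pi\,\tau(\partial_ia)$.

Let $R=\OO_\Lambda\langle z_1,\dots,z_r\rangle$ be the ring of power series whose coefficients are integral and tend to zero. It is the $\varpi$-adic completion of $\OO_\Lambda[z]$, and is a regular noetherian domain. Since $\rho'>\rho$, every $\tau(f_j)$ lies in $R[1/\varpi]$. Hence $\tau(K)$ is contained in the fraction field $K'$ of $R$. We claim that
\[
 G=\pi^{mr}\tau(g)\quad\text{belongs to } R.
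\]
The constant term of $G$ is $\pi^{mr}g$. So the claim gives $v(g)\ge mr\rho$, which is a contradiction.

Since $R$ is normal, it suffices to prove that $w(G)\ge0$ for the valuation $w$ of each height one prime of $R$. We first check that $w\circ\tau$ is trivial or divisorial. Take \'etale coordinates $y_1,\dots,y_n$ at the generic point of a divisor defining $v$. The derivations $\delta_i=\varpi\,\partial/\partial y_i$ extend continuously to $\Lambda$ and preserve $\OO_\Lambda$. Acting on coefficients, they preserve $R$, and therefore also the local ring of $w$. The power series $\det(\delta_i\tau(y_j))$ has constant term $\varpi^n\ne0$. Thus Lemma \ref{divisorial} applies to the embedding $\tau:K\to K'$.

By \eqref{criterion} there is $a=(a_1,\dots,a_r)\in K^r$ with $w(\tau(a_i))\ge0$ for all $i$ and $w(\tau(h_a))\le0$. If $w\circ\tau$ is trivial we simply take $a=x$. From $h_a=\det(\partial_ja_i)^m/g$ we get
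\[
 G\cdot\tau(h_a)=\det\bigl(\partial\tau(a_i)/\partial z_j\bigr)^m .
\]
The derivations $\partial/\partial z_j$ preserve the local ring of $w$, so the right-hand side lies in that ring. Hence $w(G)\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By \eqref{pole}, the conclusion is equivalent to the inequality of divisors $mE\le\dv_Ys+\Sigma$ on a model where $I_Y$ becomes $\OO(-E)$. So it is preserved under extension of $k$. The data descend to a countable algebraically closed subfield, over which $s$ is still b-regular. We may therefore assume that $k$ is countable. Then $K$ is countable, and so is the set of prime divisors of $X$.

\smallskip
\noindent\emph{Choice of the divisors.}
Fix a finite affine cover of $X$. For each chart fix a system $f$ of generators of its coordinate ring. Let $x\in K^r$ with $dx\ne0$. The derivations $\partial_i$ create no poles outside a fixed divisor of $X$, and along that divisor they raise the order of a pole by a bounded amount. So the functions in \eqref{Phi} have poles bounded by $|\alpha|\Delta$, for a divisor $\Delta$ depending only on $x$ and $f$. By Lemma \ref{schwarz}, Lemma \ref{count} applies to $\Phi_{x,f}$.

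There are countably many pairs $(x,f)$. We can thus choose effective $\Q$-divisors $\Sigma_l\sim_\Q2^{-l}\varepsilon A$, for $l\ge1$, such that:
\begin{enumerate}
\item for each pair $(x,f)$ there is an $l$ with $v(\Sigma_l)\ge4\,\Phi_{x,f}(v)$ for all $v$;
\item each prime divisor of $X$ lies in the support of some $\Sigma_l$.
\end{enumerate}
Choose also a tower of models $Y_l$ such that every element of $K$ is a morphism $Y_l\to\PP^1$ for all large $l$. It suffices to find an $l$ for which $p_{Y_l}(v)\le v(\Sigma_1+\dots+\Sigma_l)$ for all $v$.

Suppose that there is no such $l$. After rescaling, we obtain valuations $v_l$ with
\[
 p_{Y_l}(v_l)=1>v_l(\Sigma_1+\dots+\Sigma_l).
\]

\smallskip
\noindent\emph{A limit valuation.}
By (2), the sequence $v_l(D)$ is bounded for every prime divisor $D$ of $X$. Hence $v_l(a)$ is bounded for every $a\in K^*$. Along a diagonal subsequence, $v_l$ converges pointwise to a valuation $v$. Writing a divisor as a difference of globally generated ones, we see that $v_l(D)\to v(D)$ for all $D$. Thus
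\begin{equation}\label{upper}
 v(\Sigma_j)\le1\qquad\text{for all } j.
\end{equation}
We also have
\begin{equation}\label{lower}
 v(h_x)\ge1\qquad\text{for all } x\in\OO_v^{\,r}.
\end{equation}
Indeed, for large $l$ either $x_i$ or $1/x_i$ is regular at the center of $v_l$ on $Y_l$. Pass to a subsequence along which, for each $i$, the same alternative holds. If it is the second one then $v(x_i)=0$. Replacing $x_i$ by $1/x_i$ multiplies $h_x$ by $\pm x_i^{-2m}$, and so does not change $v(h_x)$. After these replacements $v_l(h_x)\ge p_{Y_l}(v_l)=1$, and \eqref{lower} follows in the limit.

\smallskip
\noindent\emph{The contradiction.}
Let $\mu\ge1$ be the infimum of $v(h_x)$ over $x\in\OO_v^{\,r}$. It is finite, since there are tuples $x\in\OO_v^{\,r}$ with $dx\ne0$. We choose $\pi\in\OO_v$ and $x\in\OO_v^{\,r}$ such that
\[
 v(\pi)\le\frac1{4mr}\qquad\text{and}\qquad v(h_x)\le\mu+m\,v(\pi).
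\]
If the value group is discrete, the infimum is attained and we take $\pi=1$. If it is dense, we take any $\pi$ of sufficiently small positive value.

Let $a\in\OO_v$, and let $x'$ be obtained from $x$ by replacing $x_i$ with $a$. Then $(\partial_ia)^m=h_{x'}/h_x$ and $v(h_{x'})\ge\mu$. Hence $\partial_i\OO_v\subset\pi^{-1}\OO_v$. By the Leibniz rule,
\[
 \partial_i(\pi^{-j}\OO_v)\subset\pi^{-j-2}\OO_v\qquad\text{for all } j\ge0 .
\]
Take the generators $f$ of a chart containing the center of $v$. They lie in $\OO_v$, so $v(\partial^\alpha f_j)\ge-2|\alpha|\,v(\pi)$. Together with \eqref{lower} this gives
\[
 \Phi_{x,f}(v)\ge v(h_x)-2mr\,v(\pi)\ge\tfrac12 .
\]
By (1), some $\Sigma_l$ satisfies $v(\Sigma_l)\ge2$. This contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let $s_0,\dots,s_n$ be b-regular forms of weight $m$ with algebraically independent ratios. On some model $Y_0$ there is a globally generated divisor $M$ with $v(M)=-\min_iv(s_i/s_0)$ for all $v$, and $M$ is big. Choose a rational $\varepsilon>0$ such that $M-(n+1)\varepsilon A$ is big.

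Apply Proposition \ref{main} to each $s_i$. Let $\Sigma\sim_\Q(n+1)\varepsilon A$ be the sum of the resulting divisors, and let $Y$ dominate $Y_0$ and the resulting models. Pole orders do not increase on higher models, so
\[
 m\,v(I_Y)\le\min_iv(\dv_Ys_i)+v(\Sigma)=v(\dv_Ys_0)-v(M)+v(\Sigma)
\]
for all $v$. In the notation of \eqref{L}, this says that $\dv_Ys_0-mE\ge M-\Sigma$ on $Y'$. The left-hand side represents $mL$ and the right-hand side is big. Hence $L$ is big.

Conversely, suppose that $L$ is big for some $Y$. At the center on $Y'$ of a divisorial valuation $v$, the bundle $L$ is generated by some $dx$ with $x\in\OO_v^{\,r}$. A nonzero section $s$ of $L^{\otimes m}$ therefore has $v(h_x)\le0$. By \eqref{criterion} all such sections are b-regular, so $\F$ is of general type.
\end{proof}

\section{Degeneracy of entire leaves}

From now on $k=\C$ and $\F$ is of general type. Take $Y$, $Y'$ and the big line bundle $L$ given by Theorem \ref{model}. Let $H$ be the sum of $A$ and a very ample divisor of $Y'$, so that $H$ is very ample on $Y'$. By Kodaira's lemma there are an integer $q\ge1$ and an effective divisor $D$ with
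\begin{equation}\label{kodaira}
 qL\sim H+D .
\end{equation}
We define $Z\subset X$ as the union of $\Sing\F$, the image of $D$, and the image of the exceptional locus of $Y'\to X$. It is a proper algebraic subset.

Let $W$ be a connected complex manifold of dimension $r$. Let $\varphi:W\dashrightarrow X$ be a meromorphic map of generic rank $r$ whose image is not contained in $Z$. Assume that it is \emph{tangent} to $\F$, that is, its differential takes values in $\F$ over $X\setminus\Sing\F$. Then $\varphi$ lifts to a meromorphic map $\psi:W\dashrightarrow Y'$ whose image is not contained in $D$.

\begin{lemma}\label{restriction}
On the open set where $\psi$ is holomorphic, pull-back of $r$-forms induces a nonzero holomorphic map $\psi^*L\to K_W$.
\end{lemma}

\begin{proof}
The kernel of $\nu^*\Omega^r_Y\to L$ is a subbundle. Over $X\setminus Z$ it consists of the $r$-forms which vanish on $\F$. So the natural map $\psi^*\nu^*\Omega^r_Y\to K_W$ kills this subbundle on a dense open set, and hence everywhere. The induced map is nonzero because $\varphi$ has generic rank $r$.
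\end{proof}

What remains is the classical Ahlfors--Schwarz argument, as in \cite{KO,Dg}.

\begin{proof}[Proof of Theorem \ref{entire}]
Suppose that there is a map $\varphi$ as above with $W=\C\times\D^{r-1}$. Let $\sigma_0,\dots,\sigma_N$ be a basis of $H^0(Y',H)$, and let $\sigma_D$ be the section defining $D$. By \eqref{kodaira} and Lemma \ref{restriction}, the sections $\sigma_j\sigma_D$ pull back to forms $G_j(z)(dz_1\wedge\dots\wedge dz_r)^{\otimes q}$. The indeterminacy set of $\psi$ has codimension at least two, so the $G_j$ are holomorphic on all of $W$. They are not all zero, and $\psi=(G_0:\dots:G_N)$.

Put $u=\log\sum_j|G_j|^2$. Where $u>-\infty$, the map $\psi$ is holomorphic and $i\partial\bar\partial u$ is the pull-back of the Fubini--Study form of $Y'$. Locally on the compact manifold $Y'$, each $\sigma_j\sigma_D$ is the image of a holomorphic section of $\mathrm{Sym}^q\nu^*\Omega^r_Y$. Hence there is a constant $c$ such that
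\begin{equation}\label{MA}
 e^{u/q}\le c\,\det\bigl(\partial^2u/\partial z_i\partial\bar z_j\bigr)
 \qquad\text{wherever } u>-\infty .
\end{equation}

Choose a point $a$ with $u(a)>-\infty$, and translate the coordinates so that $a=0$. On a closed polydisc $\{|z_i|\le R_i\}$ contained in $W$, consider the continuous function
\[
 \Psi=e^{u/q}\prod_{i=1}^r\frac{(R_i^2-|z_i|^2)^2}{R_i^2}.
\]
It vanishes on the boundary, so it has a positive maximum at an interior point. At that point $u$ is smooth. Its complex Hessian is semipositive and is bounded above by the diagonal matrix with entries $2qR_i^2/(R_i^2-|z_i|^2)^2$. By \eqref{MA}, the maximum of $\Psi$ is at most $c(2q)^r$. Evaluating at the origin, we find
\[
 e^{u(0)/q}R_1^2\cdots R_r^2\le c(2q)^r .
\]
Since $R_1$ can be arbitrarily large, this is impossible.
\end{proof}

\section{Bounds for the degree of an algebraic leaf}

By an \emph{algebraic leaf} we mean an irreducible subvariety of dimension $r$ which is not contained in $\Sing\F$ and is tangent to $\F$ at its general point.

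\begin{proof}[Proof of Theorem \ref{algebraic}]
Keep $Z$ and $q$ from the previous section, and let $V\not\subset Z$ be an algebraic leaf. Choose a desingularization $W$ of $V$ on which the lift $\psi:W\to Y'$ is a morphism. By Lemma \ref{restriction} and \eqref{kodaira}, the divisor $qK_W-\psi^*H$ is linearly equivalent to an effective divisor. Since $\psi^*H$ is nef and big, $K_W$ is big and
\[
 q^r\vol(V)\ge(\psi^*H)^r\ge A^r\cdot V. \qedhere
\]
\end{proof}

On $\PP^n$ the \emph{degree} $d$ of a foliation of rank $r$ is defined by $K_\F=\OO(d-r)$. As in \cite{Pe}, the degree and the height are enough to control the constants.

\begin{corollary}
Let $\F$ be a foliation of general type on $\PP^n$, and let $A$ be a hyperplane. In Theorems \ref{entire} and \ref{algebraic} one can take for $Z$ a hypersurface, with $\deg Z$ and $q$ bounded in terms of $n$ and of the degree and the height of $\F$.
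\end{corollary}

\begin{proof}
Fix the rank, the degree and the height $h$. The foliations of this rank and degree, together with $n+1$ nonzero sections of $K_\F^{\otimes h}$, are parametrized by a scheme of finite type. Let $S$ be the set of points for which the sections are b-regular and have algebraically independent ratios. Let $T$ be an irreducible subvariety in which $S\cap T$ is dense. By noetherian induction it suffices to find a uniform bound on a nonempty open subset of $T$.

Consider the member of the family over the algebraic closure of $\C(T)$. Its sections have algebraically independent ratios, because this is an open condition. They are also b-regular. Indeed, suppose that one of them has a pole along a divisor of some model. The model, the divisor and a local generator $dx$ of the canonical bundle, with its dual vector fields, spread out over a variety dominating $T$. The section then has a pole for every member in a nonempty open subset of $T$, which contradicts the density of $S\cap T$.

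The algebraic closure of $\C(T)$ is isomorphic to $\C$ as a field, so Theorem \ref{model} applies to this member. The morphisms $Y'\to Y\to\PP^n$, the quotient $\nu^*\Omega^r_Y\to L$ and the relation \eqref{kodaira} spread out in the same way. They give one integer $q$, and hypersurfaces of one degree containing $Z$, for all members in a nonempty open subset of $T$.
\end{proof}

\section{Some Examples}

\begin{example}\label{generic}
The change of model in Theorem \ref{model} is needed even for the mildest singularities. Let $\F$ be a foliation of degree $d\ge2$ on $\PP^2$ whose $d^2+d+1$ singular points are nondegenerate and reduced. They are canonical and $K_\F=\OO(d-1)$, so $\F$ is of general type. Let $A$ be a line, and let $E$ be the exceptional divisor of the blow-up of the singular points. For $Y=\PP^2$ we have $L=(d-1)A-E$. Since $\Omega^1_{\PP^2}(2)$ is globally generated, $L+2A$ is nef. But
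\[
 L\cdot(L+2A)=(d^2-1)-(d^2+d+1)<0,
\]
so $L$ is not even pseudoeffective.
\end{example}

\begin{example}\label{saddle}
One cannot take $\Sigma=0$ in Proposition \ref{main}. Let $\F$ be generated on $\PP^2$ by $x\,\partial/\partial x+\lambda y\,\partial/\partial y$, with $\lambda\notin\Q$. Its singularities are canonical and $s=dx/x$ generates $K_\F$, so $s$ is b-regular. If $p_Y\le0$ on some model $Y$, then $s$ is a section of the bundle $L$ in \eqref{L}. By the argument of Lemma \ref{restriction}, it restricts to a holomorphic $1$-form on the invariant projective line $y=0$. This is absurd.
\end{example}

\begin{example}
The hypothesis of general type cannot be replaced by the ampleness of $K_\F$ on $X$. Among the foliations of degree $4$ on $\PP^2$ found by Lins Neto \cite{LN}, infinitely many are pencils of curves of geometric genus one. For them $K_\F=\OO(3)$, and yet entire leaves are Zariski dense.
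\end{example}

We close with two limitations. Our proof gives no explicit value for $q$ or for the degree of $Z$. Also, Theorem \ref{entire} concerns maps whose rank equals the rank of $\F$. It makes no claim about maps of smaller rank. For $\F=TX$, such a claim would contain the original conjecture of Green, Griffiths and Lang.

\end{document}
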